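\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varrho}
\newcommand{\vv}{{\bf v}}
\newcommand{\xx}{{\bf x}}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Div}{{\rm div}_x}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\title{Non--uniqueness of limits of smooth solutions in the multi--dimensional model of Chaplygin gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract:} We study the two--dimensional isentropic Euler equations for the Chaplygin gas. Admissible weak solutions of this system are known to be non--unique, and it is natural to ask whether a stronger admissibility criterion makes the problem well posed. We prove that no criterion can do so. We construct two sequences of smooth irrotational solutions whose initial data converge in a H\"older norm to the same one--dimensional data, but whose limits are different. Such data are dense among small one--dimensional sound waves, and each of them has a continuum of continuous, irrotational, energy conserving solutions. The proof uses neither convex integration nor a force. It rests on a cascade from small to large scales, in which sound is repeatedly amplified by colliding plane waves and converted to a lower frequency.

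\section{Introduction}

We are concerned with the Cauchy problem
\begin{equation}\label{eq:euler}
\begin{split}
\pa_t\vr+\Div(\vr\vv)&=0,\\
\pa_t(\vr\vv)+\Div(\vr\vv\otimes\vv)+\nabla_xp(\vr)&=0,\\
(\vr,\vv)(0,\cdot)&=U^0
\end{split}
\end{equation}
for the density $\vr>0$ and the velocity $\vv=(v_1,v_2)$ of a gas filling $\R^2$. We write $U=(\vr,\vv)$. The pressure is that of the Chaplygin gas,
\begin{equation}\label{eq:chap}
p(\vr)=-\frac1\vr .
\end{equation}
A weak solution is {\em admissible} if
\begin{equation}\label{eq:energy}
\pa_t\Big(\frac{\vr|\vv|^2}2+\frac1{2\vr}\Big)+\Div\Big(\Big(\frac{\vr|\vv|^2}2-\frac1{2\vr}\Big)\vv\Big)\le0
\end{equation}
holds in the weak sense, including the initial data. Data and solutions are called {\em 1D} if they do not depend on $x_1$ and $v_1=0$.

Convex integration has shown that the energy inequality does not give uniqueness for the isentropic Euler system. This goes back to De Lellis and Sz\'ekelyhidi \cite{DLS}. It was extended to Riemann data in \cite{CDK}, to vortex sheets in \cite{KS}, \cite{Ho}, to continuous solutions in \cite{GK} and to a dense set of data in \cite{BM}. For the pressure \eqref{eq:chap}, B\v rezina, Kreml and M\'acha \cite{BKM} found infinitely many bounded admissible solutions for all Riemann data producing a $\delta$-shock, and for some data producing contact discontinuities. They ask whether some other criterion restores uniqueness. Several candidates have been examined one at a time and found to reject the classical solution, among them maximal dissipation in global and local form \cite{CK}, \cite{BKM}, \cite{Ma} and least action \cite{MP}.

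These results leave open the possibility that a suitable criterion discards the solutions made by convex integration and yields a well--posed problem. To rule this out one needs non--uniqueness among {\em limits of smooth solutions}, because smooth solutions cannot be discarded. This program was proposed, with numerical evidence, by Bressan and Murray \cite{BrMu} for incompressible flow and by Bressan, Jiang and Liu \cite{BJL} for compressible flow. In the incompressible case, following the work of Vishik \cite{Vi} on the forced equation, non--uniqueness by instability without a force was recently obtained by Choi \cite{Ch}, by Hou, Qin, Song and Zhang \cite{HQSZ} and by Coiculescu \cite{Co}. These constructions are driven by unbounded vorticity.

We carry out the program for the Chaplygin gas, and we do so without any vorticity. Throughout the paper $\alpha=1/50$. This value is not optimized.

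\begin{theorem}\label{t:main}
Let $p(\vr)=-\vr^{-1}$. There is $\eta_0>0$ with the following property. Let $T,\eta>0$ and let $U_*$ be smooth 1D data, constant near $x_2=-\infty$ and near $x_2=+\infty$, with $\sup|U_*-(1,0)|<\eta_0$. Then there exist 1D data $U^0$ with $\|U^0-U_*\|_{C^\alpha}<\eta$ and two sequences $U_n$, $\overline U_n$ of $C^\infty$ irrotational solutions on $[0,T]\times\R^2$, with densities in $[\frac12,2]$, such that
\begin{itemize}
\item[(i)] $U_n\to U$ and $\overline U_n\to\overline U$ in $C^\alpha([0,T]\times\R^2)$, and $U(0)=\overline U(0)=U^0$;
\item[(ii)] $U_n(0)-\overline U_n(0)\to0$ in $C^\infty_c(\R^2)$;
\item[(iii)] $\overline U_n$ and $\overline U$ are 1D, and $U=\overline U$ for $|x|\ge4t$, but $U\not\equiv\overline U$ on $[0,t]\times\R^2$ for every $t>0$;
\item[(iv)] $U$ and $\overline U$ are $C^\infty$ outside the two sound fronts issuing from the line $x_2=0$.
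\end{itemize}
In particular, the translates of $U$ in $x_1$ form a continuum of distinct solutions to \eqref{eq:euler}. Each is a uniform limit of smooth irrotational solutions and satisfies \eqref{eq:energy} with equality.
\end{theorem}

\begin{theorem}\label{t:main2}
Let $p(\vr)=-\vr^{-1}$ and let $\mathcal D$ be the set of irrotational data in an arbitrarily small $C^\alpha$ neighborhood of a constant state. No map assigning to each element of $\mathcal D$ an admissible weak solution on $[0,T]$, with $\vr$, $\vr^{-1}$ and $\vv$ bounded, is continuous from $C^\alpha$ to the space of distributions.
\end{theorem}

The idea of the proof is as follows. A single plane sound wave is stable, see \cite{AW} for a result in this direction. Two periodic wave trains running through each other, however, amplify oblique sound waves by parametric resonance. The data $U^0$ contain infinitely many pairs of trains, which collide at times accumulating at $t=0$. After each collision the amplified sound crosses one more weak plane pulse, and a quadratic interaction produces a much longer wave. This wave is amplified in the next collision. An arbitrarily small seed at a very fine scale thus reaches a fixed size in a fixed time.

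The scheme of an instability relayed from small to large scales is shared with \cite{Ch}, \cite{HQSZ}, \cite{Co}. Quadratic transfer from high to low frequencies was used for the Navier--Stokes equations by Coiculescu and Palasek \cite{CP}. Resonance with oscillating coefficients is a classical source of non--uniqueness for linear hyperbolic equations \cite{CJS}, and parametric amplification on colliding domain walls is studied in \cite{BBM}. In our problem the oscillating coefficients have to come from an exact solution, and the trains of all scales persist and cross each other. We do not compute the shape of the perturbation. Instead we choose each pair of trains in response to the perturbation produced by the preceding ones.

In Section \ref{s:1D} we describe 1D solutions and the equation for their perturbations. Section \ref{s:lin} introduces the wave trains and contains the linear estimates. Section \ref{s:cal} contains the nonlinear estimates and Section \ref{s:step} the inductive step. Theorem \ref{t:main} is proved in Section \ref{s:proof}. In Section \ref{s:crit} we prove Theorem \ref{t:main2} and discuss admissibility criteria.

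\section{1D solutions and their perturbations}\label{s:1D}

In Sections \ref{s:1D}--\ref{s:proof} the physical time is denoted by $x_0$, and $t$ is a parameter. An irrotational flow is given by a potential $\Theta$ through
\begin{equation}\label{eq:pot}
\vv=\nabla_x\Theta,\qquad \vr=(2\pa_{x_0}\Theta+|\nabla_x\Theta|^2)^{-1/2}.
\end{equation}
System \eqref{eq:euler} then reduces to the continuity equation, which is the Euler--Lagrange equation of $\int(2\pa_{x_0}\Theta+|\nabla_x\Theta|^2)^{1/2}$. This integral is the area of the graph of $\Theta$ for the Minkowski metric $-2\,dx_0\,d\Theta+dx_1^2+dx_2^2$. So irrotational flows are timelike minimal graphs, as observed by Bordemann and Hoppe \cite{BH}.

We use parameters $(t,y,z)$ and put $u=t-y$, $w=t+y$. Given smooth {\em profiles} $a(u)$, $b(w)$ with $|a|,|b|\le\frac1{10}$ and a function $\chi(t,y,z)$ with small gradient, set
\[
X=u+\int_0^wb^2,\qquad Y=w+\int_0^ua^2,\qquad Z=\int_0^ua-\int_0^wb+\chi,
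\]
and consider the hypersurface
\begin{equation}\label{eq:param}
x_0=\frac{X+Y}2+Z,\qquad x_1=z,\qquad x_2=\frac{Y-X}2,\qquad 2\Theta=\frac{X+Y}2-Z.
\end{equation}
The ambient metric is $-dX\,dY+dz^2+dZ^2$. For $\chi=0$ this is the solution of Barbashov and Chernikov \cite{BC}. It is a 1D flow with
\begin{equation}\label{eq:riem}
v_2-\frac1\vr=\frac{a-1}{a+1},\qquad v_2+\frac1\vr=\frac{1+b}{1-b}.
\end{equation}

For a function $r(u,w)$ we write
\[
\Omega=(1+r)^2,\qquad B=(1-r)^2,\qquad J=\frac{1-r}{1+r},\qquad A=J^2 .
\]
With $r=ab$, the square of the area element of \eqref{eq:param} is
\begin{align*}
&(1-r^2)^2(1+\chi_z^2)-4\big(a(1+r)+\chi_u-a^2\chi_w\big)\big(-b(1+r)+\chi_w-b^2\chi_u\big)\\
&\qquad=(\Omega+l)^2-B(4\chi_u\chi_w-\Omega\chi_z^2),\qquad l=2(b\chi_u-a\chi_w).
\end{align*}
Hence the area element equals
\[
\Omega+l-\frac12\Big(1-\frac l\Omega\Big)(4A\chi_u\chi_w-B\chi_z^2)+O(|\pa\chi|^4),
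\]
where $\pa\chi=(\chi_t,\chi_y,\chi_z)$. Since $l$ is a divergence, the hypersurface is minimal if and only if
\begin{equation}\label{eq:chi}
L[ab]\chi=\NN(\chi),\qquad L[r]f:=4f_{uw}-\Omega f_{zz}+\frac2A(A_uf_w+A_wf_u).
\end{equation}
Note that $L[0]=\Box=\pa_t^2-\pa_y^2-\pa_z^2$. Solutions of $\Box f=0$ are called {\em free waves}. We need only the following properties of $\NN$.
\begin{itemize}
\item $\NN(\chi)=H\chi$, where $H=h^{\mu\nu}\pa_\mu\pa_\nu+h^\mu\pa_\mu$. The coefficients $h$ are smooth functions of $a,b,\pa\chi$ which vanish with $\pa\chi$, and the $h^\mu$ also depend linearly on $a',b'$.
\item $\NN=\mathcal Q+$ terms of order at least three. The quadratic part $\mathcal Q$ is odd in $(a,b)$. Where $b\equiv0$,
\begin{equation}\label{eq:Q}
\mathcal Q(\chi)=-\pa_u(4a\chi_w^2)-\pa_w\big(a(8\chi_u\chi_w-\chi_z^2)\big)+\pa_z(2a\chi_w\chi_z).
\end{equation}
\end{itemize}
The equation is invariant under $(u,w,a,b,\chi)\mapsto(w,u,b,a,-\chi)$. The substitution $\psi=Jf$ gives
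\begin{equation}\label{eq:psi}
JL[ab]f=4\psi_{uw}+4V\psi-\Omega\psi_{zz},\qquad V=\frac{2a'b'}{(1+ab)^2}.
\end{equation}

We put
\[
\CC=\{u,w\ge0,\ |z|\le2\sqrt{uw}\},\qquad \Sigma(c)=\{\min(u,w)\le c\}.
\]
The convex cone $\CC$ contains the forward light cones of $L[r]$, and all our perturbations will be supported in $\CC$. We write $\xx=(y,z)$, with dual variable $\xi$, and $\kappa$ is the component of $\xi$ dual to $z$. The norm of $L^2(\R^2_\xx)$ is $\|\cdot\|$, and
\[
|f|_{s,t}=\sup_{t'\le t}\sum_{|\gamma|\le s}\|\pa_{t,y,z}^\gamma f(t')\| .
\]

The first lemma says that a weak wave, however rough, causes no growth when it crosses a smooth one.

\begin{lemma}\label{l:cross}
There are $c_0,C>0$ such that the following holds. If $\|a\|_{L^\infty(0,2)}\|b\|_{C^2[0,2]}\le c_0$, $L[ab]f=F$ and $f$ is supported in $\CC$, then for $u,w\le2$
\[
\|f(u,w,\cdot)\|_{L^2(\R)}\le C\|F\|_{L^2([0,u]\times[0,w]\times\R)} .
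\]
\end{lemma}

\begin{proof}
By causality we may set $F=0$ outside $[0,u]\times[0,w]\times\R$. Take the Fourier transform in $z$ of \eqref{eq:psi}, keeping the same letters. Regard $\phi=\psi_w$ as a function of $u$ with values in $L^2((0,2),e^{-w}dw)$, and let $K=\int_0^w$. Then
\[
\phi_u+a'\,q(a)K\phi+\tfrac14\kappa^2\Omega K\phi=\tfrac14JF,\qquad q(\sigma)=\frac{2b'}{(1+\sigma b)^2}.
\]
For $|\sigma|\le\|a\|_{L^\infty}$ define operators $\mathsf S(\sigma)$ by $\mathsf S'=\mathsf SqK$, $\mathsf S(0)=I$. Then $\mathsf S=I+\mathsf RK$ with $\mathsf R=\int_0^\sigma\mathsf Sq$. As $\|q\|_{C^1}\le C\|b\|_{C^2}$, the norm of $\mathsf R$ on $L^2$ and on $H^1$ is $O(c_0)$. With $\mathsf S=\mathsf S(a(u))$, the term containing $a'$ drops out:
\[
\pa_u(\mathsf S\phi)=-\tfrac14\kappa^2\mathsf S\Omega\psi+\tfrac14\mathsf SJF .
\]
Now $\langle\mathsf S\Omega\psi,\mathsf S\phi\rangle=\langle\Omega\psi+\mathsf RK\Omega\psi,\psi_w+\mathsf R\psi\rangle$, and
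\[
2\,{\rm Re}\langle\Omega\psi,\psi_w\rangle=e^{-2}\Omega|\psi|^2\big|_{w=2}+\int_0^2(\Omega-\Omega_w)|\psi|^2e^{-w}dw .
\]
The other three products are $O(c_0)(\|\psi\|_{L^2}^2+|\psi(2)|^2)$, as we see after integrating by parts in $\langle\mathsf RK\Omega\psi,\psi_w\rangle$. So ${\rm Re}\langle\mathsf S\Omega\psi,\mathsf S\phi\rangle\ge0$ for small $c_0$. Thus $\pa_u\|\mathsf S\phi\|_{L^2}\le C\|F\|_{L^2}$ uniformly in $\kappa$, and Plancherel's theorem concludes the proof.
\end{proof}

\section{Wave trains}\label{s:lin}

Set
\[
\La_k=\exp(100^k),\qquad\theta_k=\exp(-1000^k),\qquad S_k=3\La_k^{-20},\qquad T_k=\La_k^{-1}.
\]
When $k$ is fixed we write $\La=\La_k$ and $\ep=1/\La$. Thus $\La_{k+1}=\La^{100}$, $\theta_{k+1}=\theta_k^{1000}$, and $\theta_k$ is smaller than any power of $\ep$ as $k\to\infty$. We often use {\em $k$-units}, in which $t,y,z$ are measured in multiples of $\La^{-23}$ and the unknown is not rescaled. This does not change the form of $L$ or the energy norm $\|\pa f\|$. In $k$-units
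\[
T_{k+1}=\La^{-77},\qquad S_k=3\La^3,\qquad T_k=\La^{22}.
\]
Define $\tau_k$ by
\begin{equation}\label{eq:tau}
\theta_{k+1}^2e^{2\ep\tau_k}=\theta_k^{3/4},\qquad\text{so that}\qquad 1\ll\ep\tau_k\le1000(\log\La)^{3/2}.
\end{equation}
Fix a smooth nondecreasing function $\zeta_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\varphi(\sigma)=\exp\big(-1/((\sigma-\frac12)(3-\sigma))\big)$ on $(\frac12,3)$ and $\varphi=0$ elsewhere.

\begin{definition}[Stage]\label{d:stage}
In $k$-units, an {\em amplifier} is a pair of profiles
\[
a^\circ(u)=\pm\sqrt{2\ep}\,m(u-u_0)\cos(u-u_0),\qquad b^\circ(w)=\pm\sqrt{2\ep}\,m(w-w_0)\cos(w-w_0)
\]
with a common sign, where $m(\sigma)=\zeta_0(\ep\sigma)\zeta_0(\ep(\tau-\sigma))$, $0\le\tau\le\tau_k$ and $\La\le u_0,w_0\le\frac52\La^3$. The {\em converter} is the profile $c(\sigma)=\La^{-30}\varphi(\La^{-13}\sigma)$. A {\em stage} of index $k$ is a pair $(a_k,b_k)$ obtained from an amplifier by adding the converter to one of its profiles or to neither.
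\end{definition}

Fix smooth profiles $a_*,b_*$ with bounded derivatives, vanishing near $0$, with $|a_*|,|b_*|\le\frac1{20}$. Our profiles will be
\begin{equation}\label{eq:profiles}
a=a_*+\sum_{k=k_0}^Na_k,\qquad b=b_*+\sum_{k=k_0}^Nb_k .
\end{equation}
Stages with larger index act earlier. Let $a_{<k}=a_*+\sum_{k_0\le j<k}a_j$. In the original units $a_k$ is supported in $(T_{k+1},T_k)$, $a_{<k}$ vanishes on $[0,\La^{-1/4}]$, and
\begin{equation}\label{eq:sizes}
\|a_k\|_{C^j}\le C_j\La^{23j-1/2},\qquad\|a_{<k}\|_{C^j}\le C_j\La^{0.23j}.
\end{equation}
The same holds for $b$.

\medskip
{\em Conventions.} The letter $P$ denotes a power $\La^C$. The exponent may change from line to line and may depend on the number of derivatives involved. It never depends on $k$, $k_0$, $N$ or the choice of the stages. The symbols $\La^{o(1)}$ and $O(\La^{-\infty})$ refer to $k\to\infty$, with the same uniformity. Each estimate is asserted for all $k$ above a threshold depending only on $a_*,b_*$, the number of derivatives and the required power of $\La$. The construction uses finitely many estimates, and $k_0$ is taken above their thresholds.

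\medskip
Let $L^\circ=L[a^\circ b^\circ]$. This operator does not depend on the sign of the amplifier, and $L^\circ=\Box$ unless $t_0\le t\le t_0+\tau$, where $t_0=(u_0+w_0)/2$. Until Lemma \ref{l:exit} inclusive we use $k$-units. We first show that $L^\circ$ amplifies only frequencies $|\xi|\le2$, and at a rate of at most $2\ep$.

\begin{lemma}\label{l:normal}
Let $H=h^{\mu\nu}\pa_\mu\pa_\nu+h^\mu\pa_\mu$ have real coefficients with $\|h\|_{C^1}\le\ep^2$, and let $(L^\circ-H)f=F$. There is a functional $E(t)=(1+O(\ep))\|\pa f(t)\|^2$ such that for $t_0\le t\le t_0+\tau$
\[
E'\le4\ep\,\|{\bf 1}_{|D|\le2}\,\pa f\|^2+C\ep^2E+C\|F\|E^{1/2}.
\]
\end{lemma}

\begin{proof}
We use the Calder\'on--Coifman--Meyer commutator estimate \cite{CM}: for a scalar symbol $\sigma(\xi)\in S^0_{1,0}$, the operators $[\sigma(D),\phi]$ and $[\sigma(D),\phi]\nabla$ have norm $O(\|\nabla\phi\|_{L^\infty})$ on $L^2$.

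We may take $f$ real and translate so that $u_0=w_0=0$. Then $r=\ep M(\cos2t+\cos2y)$ with $M=m(u)m(w)\in[0,1]$ and $\pa M=O(\ep)$. Write the equation as $f_{tt}=g^{0j}f_{tj}+g^{ij}f_{ij}+\dots$ and put $W=J\,(f_t,(g^{ij})^{1/2}\nabla f)$. Then $W=\pa f+O(\ep|\pa f|)$ and
\[
W_t=i\mathsf A(D)W+(R^j\pa_j+R^0)W+O(|F|),\qquad\mathsf A(\xi)=\begin{pmatrix}0&\xi^T\\ \xi&0\end{pmatrix},
\]
where the $R^j$ are symmetric and $\|R^j\|_{C^1}+\|R^0\|_{L^\infty}=O(\ep)$. We omit the contribution of $F$ from now on.

For $H=0$ we have $\|W\|^2=\int Af_t^2+Af_y^2+Bf_z^2$, whose derivative is $\int-A_tf_t^2+A_tf_y^2+B_tf_z^2$. Here $A=1-4r+O(r^2)$, $B=1-2r+r^2$ and $r_t=-2\ep M\sin2t+O(\ep^2)$. The operator $H$ contributes $O(\ep^2)\|W\|^2$. Therefore
\begin{equation}\label{eq:dW}
\frac d{dt}\|W\|^2=-2\ep\,{\rm Im}\,e^{2it}\langle M\mathsf QW,W\rangle+O(\ep^2)\|W\|^2,\qquad\mathsf Q={\rm diag}(4,-4,-2).
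\end{equation}

Let $\Pi_j(\xi)$, $j=0,\pm1$, be the eigenprojection of $\mathsf A$ for the eigenvalue $j|\xi|$. With $\nu=\kappa^2/|\xi|^2$ one finds $\Pi_{\pm1}\mathsf Q\Pi_{\pm1}=\nu\Pi_{\pm1}$ and $|\Pi_1\mathsf Q\Pi_{-1}|=4-\nu\le4$. Take smooth radial cutoffs $\sigma_0,\sigma_1$ with values in $[0,1]$, equal to $1$ near $\xi=0$ and near $|\xi|=1$, and supported in $|\xi|<\frac12$ and in $\frac12<|\xi|<\frac32$ respectively. Define
\[
\Gamma=\sum_{j,l}\frac{c_{jl}}{2+(l-j)|\xi|}\,\Pi_j\mathsf Q\Pi_l+\frac{(1-\sigma_0)\nu}2\,\Pi_0,
\]
where $c_{jl}=\sigma_0$ if $jl=0$, $c_{1,-1}=1-\sigma_1$, and $c_{jl}=1$ otherwise. The symbol $\Gamma$ is smooth, because near $\xi=0$ it is the unique solution of $2\Gamma+[\Gamma,\mathsf A]=\mathsf Q$. For large $\xi$ it is the scalar $\nu/2$ plus a symbol of order $-1$. The commutator estimate and the symmetry of the $R^j$ thus give
\[
\frac d{dt}\,e^{2it}\langle M\Gamma(D)W,W\rangle=ie^{2it}\langle M(2\Gamma+[\Gamma,\mathsf A])(D)W,W\rangle+O(\ep)\|W\|^2 .
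\]
Set $E=\|W\|^2-2\ep\,{\rm Re}\,e^{2it}\langle M\Gamma(D)W,W\rangle$. Then $E'$ is given by the right hand side of \eqref{eq:dW} with $\mathsf Q$ replaced by $\mathsf Q-2\Gamma-[\Gamma,\mathsf A]$. This symbol is $\sigma_1\Pi_1\mathsf Q\Pi_{-1}$ plus terms having $(1-\sigma_0)\Pi_0$ on one side.

Since $\Pi_0(D)\pa f=0$, we have $\|\Pi_0(D)W\|=O(\ep)\|W\|$. Moreover $M$ commutes with smooth multipliers of order zero up to $O(\ep)$. So the terms with $\Pi_0$ contribute $O(\ep^2)E$. Up to the same error, the remaining term contributes at most
\[
8\ep\,\|{\bf 1}_{|D|\le2}\Pi_1W\|\,\|{\bf 1}_{|D|\le2}\Pi_{-1}W\|\le4\ep\,\|{\bf 1}_{|D|\le2}W\|^2. \qedhere
\]
\end{proof}

Let $G(t)=\exp\big(2\ep\min\{(t-t_0)_+,\tau\}\big)$. Since $\ep^2\tau\le1$, solutions of $L^\circ f=F$ satisfy for $t\ge t_1$
\begin{equation}\label{eq:up}
\|\pa f(t)\|\le C\frac{G(t)}{G(t_1)}\|\pa f(t_1)\|+C\int_{t_1}^t\frac{G(t)}{G(t')}\|F(t')\|\,dt' .
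\end{equation}
The operator $L^\circ$ preserves the frequency $\kappa$. {\em For the part of $f$ with $|\kappa|>2$, the factor $G$ in \eqref{eq:up} can be replaced by $1$.} By Plancherel's theorem and continuity in $\kappa$, \eqref{eq:up} also holds for each fixed $\kappa\neq0$, with norms in $L^2(dy)$. Finally,
\begin{equation}\label{eq:high}
\|\pa f(t)\|_{H^s}\le\La^{o(1)}\Big(\|\pa f(t_1)\|_{H^s}+\sup_{[t_1,t]}\|\pa f\|+\int_{t_1}^t\|F\|_{H^s}\Big).
\end{equation}
To prove this, apply Lemma \ref{l:normal} to $\pa_y^i\pa_z^jf$, by induction on $i+j$ and, for fixed $i+j$, on $i$. The only variable coefficient in the principal part of $L^\circ$ multiplies $\pa_z^2$. Hence the commutator is bounded by $C\ep$ times the energy norm of $\pa_y^{i-1}\pa_z^{j+1}f$ and energy norms of lower order, and it vanishes for $i=0$. Each step loses a factor $C(1+\ep\tau)=\La^{o(1)}$.

Next we show that the rate $2\ep$ is attained.

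\begin{lemma}\label{l:gain}
Let $\tau=\tau_k$ and translate so that $u_0=w_0=0$. There is a unit vector $\xi_0$ with second component $2\ep^{1/4}$ such that, for either sign, the solution of $L^\circ f=0$ which equals $e^{i(\pm t+\xi_0\cdot\xx)}$ for $t\le0$ satisfies
\[
|\pa_\pm f(\tau,y_\pm,0)|\ge\La^{-o(1)}e^{2\ep\tau}
\]
for some $|y_\pm|\le\tau$ and some $\pa_\pm\in\{\pa_u,\pa_w\}$.
\end{lemma}

\begin{proof}
Complex conjugation combined with $\xx\mapsto-\xx$ exchanges the signs, so we treat the sign $+$. For $\kappa=2\ep^{1/4}$, equation \eqref{eq:psi} reads
\[
\psi_{uw}+\big(\ep^{1/2}+4\ep M\sin u\sin w+O(\ep^{3/2})\big)\psi=0,
\]
with the error supported in $[0,\tau]^2$. Let $\lambda\approx\ep^{1/2}$ be the small root of $\lambda(1-\lambda)=\ep^{1/2}$. Put
\[
e_1=e^{i((1-\lambda)u+\lambda w)},\qquad e_2=e^{-i(u+w)}e_1,\qquad\xi_0=(2\lambda-1,\kappa).
\]
Both $e_j$ are annihilated by $\pa_u\pa_w+\ep^{1/2}$. Let $\phi_1,\phi_2$ solve
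\[
\pa_w\phi_1=\ep M\phi_2,\qquad\pa_u\phi_2=\ep M\phi_1,\qquad\phi_1=1\text{ for }w\le0,\qquad\phi_2=0\text{ for }u\le0 .
\]
Outside the quadrant $u,w\ge0$ we have $\phi_1=1$ and $\phi_2=0$. Inside it, iteration gives $0\le\phi_j\le e^{2\ep t}$. It follows that the first derivatives of $\phi_j$ are $O(\ep e^{2\ep t})$ and that $\pa_u\pa_w\phi_j=O(\ep^2e^{2\ep t})$. All terms of the iteration are nonnegative and $M=1$ on $[\La,\tau-\La]^2$. Hence
\begin{equation}\label{eq:bessel}
\phi_1\ge\sum_{j\ge0}\frac{(\ep\tau-3)^{2j}}{j!^2}\ge\frac{e^{2\ep\tau}}{C\sqrt{\ep\tau}}\qquad\text{for }\tau-2\La\le u\le\tau-\La,\ w\ge\tau .
\end{equation}

Insert $\phi_1e_1+i\phi_2e_2$ into the equation, using $4\sin u\sin w=2\cos(u-w)-2\cos(u+w)$. The terms proportional to $e_1$ and $e_2$ cancel up to $O(\ep^{3/2}e^{2\ep t})$. The six other terms have the form $\ep M\phi_j$ times an exponential on which $\pa_u\pa_w+\ep^{1/2}$ acts as multiplication by $-2$, $2(1-\lambda)$ or $2\lambda$. Dividing by these numbers, we remove them by corrections of size $O(\ep^{1/2}e^{2\ep t})$.

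The resulting approximate solution has residual $O(\ep^{3/2}e^{2\ep t})$, supported in $|y|\le t$. By \eqref{eq:up} its error at $t=\tau$ has energy norm $O((\ep\tau)^{3/2}e^{2\ep\tau})$ in $L^2(dy)$. By \eqref{eq:bessel} its $u$-derivative at $t=\tau$ is at least $\La^{-o(1)}e^{2\ep\tau}$ in modulus on an interval of length $\La$. The lemma follows, since $\ep\tau=\La^{o(1)}$.
\end{proof}

We also need a standard fact about free waves. For $1/P\le\kappa_-\le\kappa_+\le P$ let
\[
\beta(\xi)=\zeta_0(|\kappa|/\kappa_--1)\,\zeta_0(2-2|\xi|/\kappa_+),\qquad\vartheta=\kappa_-/\kappa_+ .
\]
This cutoff is supported in $\{|\kappa|\ge\kappa_-,\,|\xi|\le\kappa_+\}$ and equals $1$ on $\{|\kappa|\ge2\kappa_-,\,|\xi|\le\kappa_+/2\}$.

\begin{lemma}\label{l:exit}
Let $f$ be a free wave whose Cauchy data at $t=0$ are supported in $|\xx|\le R$ and have norm at most $1$ in $L^2\times H^{-1}$. Then $\beta(D)f$ and its derivatives are $O(\La^{-\infty})$ at the points where $\vartheta t\ge\La^{1/2}(R+1/\kappa_-)$ and $|z|\le\vartheta t/2$.
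\end{lemma}

\begin{proof}
The kernels expressing $\beta(D)f$ through the data have phases $\Phi=\xi\cdot(\xx-\xx')\pm t|\xi|$ with $|\xx'|\le R$. On the support of $\beta$ we have $|\pa_\kappa\Phi|\ge t|\kappa|/(4|\xi|)$ and $|\pa_\kappa^j\Phi|\le C_j|\kappa|^{1-j}|\pa_\kappa\Phi|$. So each integration by parts in $\kappa$ gains a factor $C(\vartheta t\kappa_-)^{-1}\le C\La^{-1/2}$.
\end{proof}

We return to the original units. The next estimate follows the trains of stage $k$ through all later trains.

\begin{proposition}\label{p:lin}
Let $L_k=L[a_kb_k+a_kb_{<k}+a_{<k}b_k]$, $s\ge5$, $t\le1$, and let $H$ have real coefficients with $|h|_{s-1,t}\le\theta_k^{1/5}$. Every smooth $f$ supported in $\CC\cap\{u,w\ge T_{k+1}\}$ satisfies
\[
|f|_{s,t}\le P\big(|f|_{1,\min(t,S_k)}+|(L_k-H)f|_{s-1,t}\big).
\]
\end{proposition}

\begin{proof}
{\em Step 1.} We claim that
\begin{equation}\label{eq:basic}
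\sup_{[0,t]}\|\pa f\|\le P\sup_{[0,t]}\big(\|f\|+\|\pa f\|_{H^{-1}}+\|(L_k-H)f\|\big).
\end{equation}
Up to time $S_k$ we have $L_k=L^\circ$ on $\CC$. There we use Lemma \ref{l:normal} during the collision and the usual energy estimate before and after it. Between $S_k$ and $2T_k$ the coefficient $r$ is, on $\CC$, zero or the product of the converter and an amplifier profile. Thus $|\pa r|\le1$ and the usual energy estimate applies.

After $T_k$ we have $r=a_kb_{<k}+a_{<k}b_k$, with disjoint supports. We use \eqref{eq:psi} with the multiplier $\mathcal X\psi$, $\mathcal X=u^2\pa_u+w^2\pa_w$:
\begin{align*}
(4\psi_{uw}-\Omega\psi_{zz})\mathcal X\psi={}&\pa_w\big(2u^2\psi_u^2+\tfrac12w^2\Omega\psi_z^2\big)+\pa_u\big(2w^2\psi_w^2+\tfrac12u^2\Omega\psi_z^2\big)\\
&-\pa_z(\Omega\psi_z\mathcal X\psi)-\big(2t\Omega+\tfrac12\mathcal X\Omega\big)\psi_z^2 .
\end{align*}
We have $u^2|a_k'|\le\La^{-2}$ and $|a_kb_{<k}'|\le\La^{-1/4}$, and likewise with $a,b$ exchanged. So $|\mathcal X\Omega|\le Ct$, and the last term is at most $C/t$ times the energy density. Gronwall's lemma loses a factor $T_k^{-C}\le P$. As $u,w\ge T_{k+1}$, this energy is equivalent to $\|\pa\psi\|^2$ up to factors $P$. The terms with $h$ are therefore negligible after the usual integration by parts, and $\|V\psi\|\le P\|f\|$. This proves \eqref{eq:basic}.

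{\em Step 2.} Apply \eqref{eq:basic} to $\pa_y^i\pa_z^jf$, $1\le i+j\le s-1$, in the order used for \eqref{eq:high}, and recover the time derivatives from the equation. The commutators with $H$ are $O(|h|_{s-1,t}|f|_{s,t})$ and can be absorbed. We get
\[
|f|_{s,t}\le P\big(|f|_{1,t}+|(L_k-H)f|_{s-1,t}\big),
\]
which is the assertion for $t\le S_k$. Here $|f|_{1,t}$ can be replaced by $|f|_{0,t}$, because $|f|_{1,t}\le C(\delta|f|_{2,t}+\delta^{-1}|f|_{0,t})$ for $0<\delta<1$.

{\em Step 3.} Since $|Hf|_{0,t}\le C\theta_k^{1/5}|f|_{2,t}$, it remains to prove for $t\ge S_k$ that
\[
|f|_{0,t}\le P\big(|f|_{1,S_k}+|L_kf|_{0,t}\big).
\]
Up to time $2T_k$ the right hand side bounds even the energy norm of $f$. So it also bounds $|F|_{0,t}$, where $F=L_k\tilde f$ and $\tilde f=\zeta_0(t/T_k-1)f$. Let $f_0,f_1,f_2$ be the solutions with source $F$ and zero data for the operators $\Box$, $L[a_kb_{<k}]$ and $L[a_{<k}b_k]$. By causality $f_1=f_0$ for $w\le2T_k$ and $f_2=f_0$ for $u\le2T_k$. It follows that $\tilde f=f_1+f_2-f_0$. Lemma \ref{l:cross} or its mirror image applies to each term, since $\|a_k\|_{L^\infty}\|b_{<k}\|_{C^2}\le C\La^{-0.04}$ by \eqref{eq:sizes}.
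\end{proof}

\section{Calibrated stages}\label{s:cal}

Fix a nonzero smooth function $\phi_0\ge0$ with compact support in $\CC\cap\{t<1\}$. We start the cascade with the seed $F_N=\theta_{N+1}^2\phi_0(\cdot/T_{N+1})$ and consider, for the profiles \eqref{eq:profiles},
\begin{equation}\label{eq:seed}
L[ab]\chi=\NN(\chi)+F_N,\qquad\chi=0\text{ for }t\le0 .
\end{equation}
The seed only serves to produce Cauchy data. For $t\ge T_{N+1}$ the function $\chi$ solves \eqref{eq:chi}.

\begin{definition}[Calibrated stage]
Stage $k$ is {\em calibrated} if the smooth solution of \eqref{eq:seed} exists up to time $S_k$ and
\[
\|\pa\chi(S_k)\|=\theta_k,\qquad\sup_{t\le S_k}\|\pa\chi(t)\|\le\La_k\theta_k .
\]
\end{definition}

Since $\chi$ is supported in $\CC$, this property depends neither on the converter of stage $k$ nor on the stages of smaller index.

Let $\omega_k=1-\zeta_0(u/T_k-3)\zeta_0(w/T_k-3)$ and let $\chi_k$, $k\le N+1$, be the solution with zero data of
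\begin{equation}\label{eq:trunc}
L[\omega_kab]\chi_k=\omega_k\NN(\chi_k)+F_N .
\end{equation}
This is equation \eqref{eq:seed} on $\Sigma(3T_k)$, and in particular for $t\le3T_k$.

We use finite speed of propagation in the following form. Suppose two solutions on $t\le1$ have gradients at most $\theta_k^{1/5}$ and their equations agree for $u\le u_1$. Then they agree for $u\le u_1-\La_k^{-200}$, because the planes $u+\La_k^{-200}t={\rm const}$ are spacelike. The same holds for $w$, and for the intersection of two such half--spaces.

\begin{proposition}\label{p:nonlin}
Let $s\ge5$, let the stages $N,\dots,k+1$ be calibrated and let the other stages be arbitrary. As long as $|\chi_k|_{s,t}\le\theta_k^{1/4}$, we have
\begin{equation}\label{eq:apriori}
|\chi_k|_{s,t}\le P\Big(\theta_{k+1}+\sup_{[0,\min(t,S_k)]}\|\pa\chi\|\Big).
\end{equation}
If stage $k$ is calibrated too, then $\chi_k$ exists for $t\le1$ and $|\chi_k|_{s,1}\le P\theta_k$.
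\end{proposition}

\begin{proof}
For $k=N+1$ the linear part of \eqref{eq:trunc} is $\Box$ on $\CC$, so $|\chi_{N+1}|_{s,1}\le P\theta_{N+1}^2\le\theta_{N+1}$. We proceed by downward induction.

By finite speed of propagation $\chi_k=\chi_{k+1}$ on $\Sigma(2T_{k+1})$. Let
\[
f=\zeta_0(u/T_{k+1}-1)\zeta_0(w/T_{k+1}-1)\chi_k .
\]
On the support of $f$ the seed and the stages of index larger than $k$ vanish, and the linear part of \eqref{eq:trunc} is $L_k$. Write $\omega_k\NN(\chi_k)=H\chi_k$ there, computing the coefficients without those stages. Then $|h|_{s-1,t}\le P\theta_k^{1/4}$. Moreover $(L_k-H)f$ is a commutator of first order applied to $\chi_{k+1}$. Proposition \ref{p:lin} and Poincar\'e's inequality give
\[
|\chi_k|_{s,t}\le\La_k^{C_s}\Big(|\chi_{k+1}|_{s,1}+\sup_{[0,\min(t,S_k)]}\|\pa\chi\|\Big).
\]
Assume inductively that $|\chi_{k+1}|_{s,1}\le\La_{k+1}^{C_s+2}\theta_{k+1}$. This gives \eqref{eq:apriori}. The last quantity is smaller than $\theta_k$, so for a calibrated stage $k$ we get $|\chi_k|_{s,t}\le\La_k^{C_s+2}\theta_k$, with the same exponent. A continuity argument and the continuation criterion for quasilinear wave equations finish the proof.
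\end{proof}

Suppose that the stages $N,\dots,k$ are calibrated. On $\Sigma(2T_k)$ we write $\chi$ for $\chi_k$. On $\Sigma(T_j)\setminus\Sigma(T_{j+1})$, $j\ge k$, derivatives of the profiles are bounded by powers of $\La_j$, and those of $\chi=\chi_j$ by such powers times $\theta_j$. Consequently, with any fixed number of derivatives,
\begin{equation}\label{eq:strip}
\chi,\ (L[ab]-\Box)\chi=O(P\theta_k),\qquad\NN(\chi),\ F_N=O(P\theta_k^2)\qquad\text{on }\Sigma(2T_k).
\end{equation}
Low frequencies in $z$ are much smaller than this, because they arise only from the nonlinearity.

\begin{lemma}\label{l:low}
Let the stages $N,\dots,k$ be calibrated. Let $(u,w)\in\Sigma(2T_k)$, $t\le1$, and let $\kappa\in\mathbb C$ satisfy $|\kappa|^2uw\le4$. Then the Fourier transforms in $z$ of $\chi$, $\pa\chi$ and $(L[ab]-\Box)\chi$ at $(u,w,\kappa)$ are $O(P\theta_k^2)$.
\end{lemma}

\begin{proof}
On $\CC$ we have $|\kappa z|\le4$. On $\Sigma(T_{k+1})$ the claim follows from \eqref{eq:strip} for $k+1$, so let $u,w\ge T_{k+1}$. The three functions $(1-ab,\,a,\,b)/(1+ab)$ are annihilated by $\pa_u\pa_w+V$. With $\tilde a=a(\tilde u)$ and $\tilde b=b(\tilde w)$, so is
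\[
\mathcal R=\frac{(1-ab)(1-\tilde a\tilde b)+2a\tilde b+2\tilde ab}{(1+ab)(1+\tilde a\tilde b)} .
\]
It equals $1$ if $u=\tilde u$ or $w=\tilde w$, so it is the Riemann function of $\pa_u\pa_w+V$. By \eqref{eq:psi}, the transform of $\psi=J\chi$ satisfies
\[
\hat\psi(u,w)=\frac14\int_0^u\!\!\int_0^w\mathcal R\,\big(J\hat\NN+J\hat F_N-\kappa^2\Omega\hat\psi\big)\,d\tilde w\,d\tilde u .
\]
As $|\mathcal R|\le2$ and $|\kappa|^2uw\le4$, iteration and \eqref{eq:strip} give $\hat\psi=O(P\theta_k^2)$ on $[0,u]\times[0,w]$. Differentiating the formula involves derivatives of the profiles only at $u$ and $w$, where they are $O(P)$. Also $|\kappa|\le P$. The remaining bounds follow.
\end{proof}

\section{Passing from one stage to the next}\label{s:step}

We first choose the converter so that the bound of Lemma \ref{l:low} is attained, up to a factor $P$.

\begin{proposition}\label{p:conv}
There is an integer $n$ with the following property. If the stages $N,\dots,k$ are calibrated, the converter of stage $k$ can be chosen so that the free wave $f$ with the Cauchy data of $\chi$ at time $T_k$ satisfies
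\begin{itemize}
\item[(a)] $\big|\int y^j\pa_t^if(T_k)\,d\xx\big|\ge\theta_k^2/P$ for some $i\le1$ and $j\le n$;
\item[(b)] $f$ and its derivatives are $O(\theta_k\La^{-\infty})$ for $T_k\le t\le1$ on the supports of $a_k(u)$ and $b_k(w)$.
\end{itemize}
\end{proposition}

For $k=N+1$ there is no stage, so (b) is void, and (a) holds with $i=1$, $j=0$ because $F_N\ge0$.

\begin{proof}
We use $k$-units and write $\theta=\theta_k$, $S=S_k$, $T=T_k$. Let $g$ be the free wave with the Cauchy data of $\chi$ at time $S$. It does not depend on the converter, and it is supported in $\CC$ for $t\ge S$.

{\em Step 1: the wave moves away from $z=0$.} Before time $S$ we have $L^\circ\chi=O(P\theta^2)$ with derivatives, by \eqref{eq:strip} for $k$ and $k+1$. So \eqref{eq:high} and the calibration give $\|\pa g\|_{H^s}\le\La^2\theta$ for every fixed $s$. Hence the part of $g$ with $|\xi|\ge\La/2$ is $O(\theta\La^{-\infty})$ in every Sobolev norm. By Lemma \ref{l:low} and interpolation, so is the part with $|\kappa|\le2/S$. We apply Lemma \ref{l:exit} from time $S$, with $R=2S$, $\kappa_-=1/S$ and $\kappa_+=\La$. It shows that, with derivatives,
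\begin{equation}\label{eq:exit}
g=O(\theta\La^{-\infty})\qquad\text{for }\La^8\le t\le\La^{23},\quad|z|\le\La^{-4}t/10 .
\end{equation}
Since $|z|\le2\sqrt{uw}$ on $\CC$, this covers the two regions
\begin{equation}\label{eq:regions}
\{u\ge\La^{12},\ w\le S\}\qquad\text{and}\qquad\{t\ge T,\ \min(u,w)\le3\La^{13}\}.
\end{equation}

Because $\|\pa g\|=\theta$, there is a point with $t=\La^{13}$ where $|\pa g|\ge\theta/P$. By \eqref{eq:exit} it has $uw\ge\La^{18}/400$. By symmetry we may assume $u\ge w$, so that $\La^{13}\le u\le2\La^{13}$ and $w\ge\La^5/800$. The second derivatives of $g$ are $O(P\theta)$, so $|g|\ge\theta/P$ at a point within distance $1$. As $g$ vanishes for $|z|\ge P$, we have $|g_z|\ge\theta/P$ at some point with the same $u,w$, and hence on a ball of radius $1/P$. Thus
\begin{equation}\label{eq:pos}
\int_{\{S\le t\le T,\ w\ge\La^4\}}c(u)\,g_z^2\ge\La^{-C_0}\theta^2 .
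\end{equation}
Here and below $C_0$ does not depend on $n$.

{\em Step 2: two choices.} Let $\chi^0$ be the solution without converter, and $\chi^1$ the solution with the converter added to $a^\circ$. For $S\le t\le T$ and outside $\Sigma(T_{k+1})$, the product $ab$ is supported, on $\CC$, in the first region of \eqref{eq:regions}. Therefore $L_k(\chi^i-g)=O(\theta\La^{-\infty})$ for these times. The usual energy estimate applies, as in Step 1 of Proposition \ref{p:lin}. Interpolating with Proposition \ref{p:nonlin}, we obtain with derivatives
\begin{equation}\label{eq:close}
\chi^i=g+O(\theta\La^{-\infty})\qquad\text{for }S\le t\le T .
\end{equation}
Together with \eqref{eq:exit} this proves (b) for both choices.

{\em Step 3: a moment which separates them.} Put $\Psi=w^n$ and $I^i=\int(\Psi\chi^i_t-\Psi_t\chi^i)(T)\,d\xx$. Since $\Box\Psi=0$,
\[
I^1-I^0=\int_{S\le t\le T}w^n(\Box\chi^1-\Box\chi^0).
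\]
The integrand vanishes for $u\le\La^{12}$. By Lemma \ref{l:low} with $\kappa=0$ and by \eqref{eq:strip}, the region $w\le S$ contributes at most $\La^{C_0}S^n\theta^2$.

In the rest of the domain $b=0$, and $a=0$ or $a=c$. By \eqref{eq:close}, $\Box\chi^1-\Box\chi^0$ is there equal to $\La^{23}\mathcal Q(g)+O(\theta^2\La^{-\infty})$, with $\mathcal Q$ given by \eqref{eq:Q} for $a=c$. The factor $\La^{23}$ comes from the units. By \eqref{eq:exit}, on the support of $c$ the wave $g$ is negligible for $w\le S$ and at $t=T$. We may thus integrate $\mathcal Q(g)$ over the whole slab and integrate by parts. Using $8g_ug_w-g_z^2=g_z^2+\Box(g^2)$, we find
\begin{equation}\label{eq:mom}
\int w^n\mathcal Q(g)=n\int c\,w^{n-1}g_z^2+4n(n-1)\int c'\,w^{n-2}g^2+O(\theta^2\La^{-\infty}).
\end{equation}
By Step 1, $\int g^2dz\le S^2\int g_z^2dz+O(\theta^2\La^{-\infty})$. The formula for $\varphi$ gives $|c'|\le\La^{-12}c+O(\La^{-\infty})$. Since only $w\ge S$ matters, the second term of \eqref{eq:mom} is at most half of the first, up to $O(\theta^2\La^{-\infty})$. With \eqref{eq:pos} we arrive at
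\[
|I^1-I^0|\ge\theta^2\big(\La^{4(n-1)-C_0}-3^n\La^{3n+C_0}-O(\La^{-\infty})\big).
\]
Fix $n>2C_0+4$. Then $|I^i|\ge\theta^2$ for one of the two choices, and (a) follows by expanding $w^n=(T+y)^n$.
\end{proof}

We now choose an amplifier which picks up this long wave.

\begin{proposition}\label{p:amp}
Let the stages $N,\dots,k+1$ be calibrated, with the converter of stage $k+1$ chosen as in Proposition \ref{p:conv}. Then there is an amplifier for which stage $k$ is calibrated.
\end{proposition}

\begin{proof}
We use $k$-units and write $\theta=\theta_{k+1}$, $T=T_{k+1}$. Let $f$ be the free wave of Proposition \ref{p:conv} for stage $k+1$. All times below are at most $S_k$.

{\em Step 1: an upper bound for every amplifier.} We have
\[
L^\circ\chi=\NN(\chi)+F_N+(L^\circ-L[ab])\chi .
\]
The last term is supported in $\Sigma(T)$, where $L^\circ=\Box$. It is $O(P\theta)$ by \eqref{eq:strip}, and its part with $|\kappa|\le2$ is $O(P\theta^2)$ by Lemma \ref{l:low}. Only that part is amplified. So \eqref{eq:up} and \eqref{eq:apriori} give
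\[
|\chi|_{s,t}\le P_0\Big(\theta+\theta^2G(t)+G(t)\int_0^t\frac{|\chi|_{s,t'}^2}{G(t')}\,dt'\Big)
\]
for a fixed power $P_0$ of $\La$, as long as $|\chi|_{s,t}\le\theta_k^{1/2}$. By \eqref{eq:tau}, $\theta^2G\le\theta_k^{3/4}$. Hence the bound $|\chi|_{s,t}\le2P_0\theta+P_1\theta^2G(t)$, with $P_1=20P_0^3S_k$, improves itself. So $\chi$ exists up to time $S_k$ and
\begin{equation}\label{eq:upper}
|\chi|_{s,t}\le P\big(\theta+\theta^2G(t)\big)\le P\theta_k^{3/4},\qquad|\NN(\chi)|_{s,t}\le P\theta^2G(t),\qquad\|L^\circ\chi\|\le P\theta_k^{3/2}.
\end{equation}
Let $\chi^{\rm lin}$ be the solution of $L^\circ\chi^{\rm lin}=0$ which equals $f$ before the collision. By \eqref{eq:up}, \eqref{eq:high} and Lemma \ref{l:low}, it also obeys the first bound in \eqref{eq:upper}.

{\em Step 2: $f$ contains a resonant frequency.} By Lemma \ref{l:low}, the spatial Fourier transforms of $f(T)$ and $f_t(T)$ are bounded by $\La^C\theta^2$ on the complex polydisc of radius $1/T=\La^{77}$. By (a), one of them has a Taylor coefficient of order at most $n$ whose size is at least $\La^{-C}\theta^2$.

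Consider the real disc $|\xi-\xi_0|\le\La^{-3}$, with $\xi_0$ from Lemma \ref{l:gain}. By equivalence of norms on polynomials, the Taylor polynomial of degree $d\ge n$ has supremum at least $C_d^{-1}\La^{-C-3d}\theta^2$ on this disc. The remainder is at most $C_d\La^{C-77d}\theta^2$. Fix a large $d$ and write $\hat f(t,\xi)=\sum_\pm f_\pm(\xi)e^{\pm i|\xi|t}$. We obtain a point $\xi_1$ of the disc and a sign such that
\begin{equation}\label{eq:res}
|f_\pm(\xi_1)|\ge\theta^2/P .
\end{equation}

{\em Step 3: the position of the amplifier.} Let $\tau=\tau_k$ and take $y_\pm,\pa_\pm$ from Lemma \ref{l:gain}, with the sign of \eqref{eq:res}. For $t_0\ge T$ and any $\xx_0=(y_0,z_0)$, place the coefficients of $L^\circ$ at $u_0=t_0-y_0$, $w_0=t_0+y_0$ and set
\[
g(t_0,\xx_0)=e^{-2\ep\tau}\,\pa_\pm\chi^{\rm lin}(t_0+\tau,\,y_0+y_\pm,\,z_0).
\]
Since $e^{2\ep\tau}\ge1/\theta$, the linear bound in Step 1 gives $|g|\le P\theta^2$.

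We can write $g(t_0,\xx_0)=\ell\big(f(t_0+\cdot,\xx_0+\cdot)\big)$ for a fixed linear functional $\ell$ on free waves, which depends only on the Cauchy data at $t=0$ in $|\xx|\le3\tau$. So $g$ is itself a free wave, supported in $|\xx_0|\le t_0+4\tau$, and
\[
g_\pm(\xi)=\mathfrak m(\xi)f_\pm(\xi),\qquad\mathfrak m(\xi)=\ell\big(e^{i(\pm|\xi|t+\xi\cdot\xx)}\big).
\]
Apply \eqref{eq:up} and \eqref{eq:high} to data cut off to $|\xx|\le4\tau$. This gives $|\nabla\mathfrak m|\le\La^{2+o(1)}$ near $\xi_0$. By Lemma \ref{l:gain}, $|\mathfrak m(\xi_0)|\ge\La^{-o(1)}$. Thus $|g_\pm(\xi_1)|\ge\theta^2/P$, and so $|\hat g(t_0,\xi_1)|\ge\theta^2/P$ for some $t_0\in[\La^3,\La^3+4]$.

Take the cutoff $\beta$ with $\kappa_-=\ep^{1/4}/2$ and $\kappa_+=4$. Then $\beta(\xi_1)=1$, and the kernel of $\beta(D)$ is negligible beyond distance $\La$. Hence $|\beta(D)g(t_0)|\ge\theta^2/P$ at some point. By Lemma \ref{l:exit} this point has $|z|\ge2\La^{5/2}$. The lemma applies because the bound $|g|\le P\theta^2$ on a unit time interval controls the data of $g$ in $L^2\times H^{-1}$. We conclude that there is $\xx_0$ with
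\begin{equation}\label{eq:pick}
|g(t_0,\xx_0)|\ge\theta^2/P,\qquad|z_0|\ge\La^{5/2}.
\end{equation}
As $|\xx_0|\le t_0+4\tau$, we have $u_0w_0=t_0^2-y_0^2\ge\La^5/2$. Together with $u_0+w_0=2t_0$, this shows that $u_0,w_0$ lie in the range allowed by Definition \ref{d:stage}. We fix them.

{\em Step 4: the sign of the amplifier.} The quadratic terms generated in the amplifier could cancel the linear signal \eqref{eq:pick}. We show that they cannot do so for both signs. Let $\chi^+,\chi^-$ be the solutions for the two signs and $\tau=\tau_k$, and let $\NN^\pm$ be their nonlinear terms. Let $\mathcal B$ be the unit disc at time $t_0+\tau$ around the point used in \eqref{eq:pick}, and let $\KK=(\mathcal B-\CC)\cap\CC\cap\{t\ge T\}$.

A point of $\KK$ with $u\ge u_0$ or $w\ge w_0$ has $|z-z_0|\le C\sqrt{\tau t_0}=\La^{2+o(1)}$. Points of $\KK\cap\Sigma(T)$ have $|z|\le1$. So by \eqref{eq:pick},
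\begin{equation}\label{eq:sep}
u<u_0\quad\text{and}\quad w<w_0\qquad\text{on }\KK\cap\Sigma(T).
\end{equation}
In particular $L[ab]=L^\circ$ on $\KK$. It follows that $\chi^\pm=\chi^{\rm lin}+\rho^\pm$ on $\KK$, where $L^\circ\rho^\pm=\NN^\pm$ with zero data at time $T$. By \eqref{eq:up}, \eqref{eq:high} and \eqref{eq:upper}, $\rho^\pm=O(P\theta^2G)$ with derivatives. We claim that
\begin{equation}\label{eq:cancel}
\NN^++\NN^-=O(\theta^2G\La^{-\infty})\qquad\text{on }\KK .
\end{equation}

On $\Sigma(T_{k+2})$ this follows from \eqref{eq:strip} for $k+2$; for $k=N$ this set needs no separate treatment. Elsewhere the terms of order at least three are $O(P(\theta+\theta^2G)^3)$, which is small enough. Outside $\Sigma(T)$ the two quadratic operators are opposite, so the quadratic terms add up to $O(P(\theta+\theta^2G)\theta^2G)$. On $\Sigma(T)\setminus\Sigma(T_{k+2})$, by \eqref{eq:sep}, we have $\chi^{\rm lin}=f$, and the quadratic terms are confined to the supports of $a_{k+1}$ and $b_{k+1}$. There (b) applies. This proves \eqref{eq:cancel}.

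By \eqref{eq:up} and causality, $\|\pa(\rho^++\rho^-)\|_{L^2(\mathcal B)}=O(\theta_k^{3/4}\La^{-\infty})$. On the other hand, \eqref{eq:pick} and the upper bound on the second derivatives of $\chi^{\rm lin}$ give $\|\pa\chi^{\rm lin}\|_{L^2(\mathcal B)}\ge\theta_k^{3/4}/P$. Hence for one sign, which we fix, $\|\pa\chi(t_0+\tau_k)\|\ge\theta_k^{3/4}/P$.

{\em Step 5: the length of the amplifier.} Let $\chi^\sigma$ be the solution for the amplifier of length $\sigma\in[0,\tau_k]$, and let $\mathcal E(\sigma)=\|\pa\chi^\sigma(S_k)\|$. This is a continuous function. By \eqref{eq:upper}, the energy norm changes by $O(P\theta_k^{3/2})$ after the collision. So $\mathcal E(\tau_k)>\theta_k$, while $\mathcal E(0)\le P\theta<\theta_k$. Let $\tau$ be the smallest length with $\mathcal E(\tau)=\theta_k$. It remains to show that $\|\pa\chi^\tau\|\le\La\theta_k$ during the collision.

Translate so that $u_0=w_0=0$ and let $\sigma\le\tau$. By minimality $\|\pa\chi^\sigma(\sigma)\|\le2\theta_k$. For $\chi=\chi^\sigma$ we have the identity
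\begin{align*}
&\pa_w\big(2A\chi_u^2+\tfrac12B\chi_z^2\big)+\pa_u\big(2A\chi_w^2+\tfrac12B\chi_z^2\big)-\pa_z(B\chi_z\chi_t)\\
&\qquad=A\chi_tL^\circ\chi-2A_t\chi_u\chi_w+\tfrac12B_t\chi_z^2 ,
\end{align*}
where $A_t,B_t$ are $O(\ep)$ and supported in $[0,\sigma]^2$. Put $\gamma=\sqrt{\ep\tau_k}$ and multiply by the weight
\[
\exp\big(C_1\ep\gamma\min(u,\sigma)+C_1\ep\gamma^{-1}\min(w_+,\sigma)\big).
\]
For a large constant $C_1$, the nonnegative terms produced by the derivatives of the weight dominate the last two terms of the identity. Integrate over $\{u\ge\sigma-3\La\}$ between the times $t\in[0,\sigma]$ and $\sigma$. Energy only enters through the boundary $u=\sigma-3\La$, and on this set the weight varies by a factor $e^{C\gamma}$. By \eqref{eq:tau} this factor is $\La^{o(1)}$. The source term is $O(P\theta_k^{9/4})$ by \eqref{eq:upper}. Arguing in the same way for $w$, we get
\[
\|\pa\chi^\sigma(t)\|_{L^2(\max(u,w)\ge\sigma-3\La)}\le\La^{o(1)}\theta_k,\qquad0\le t\le\sigma .
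\]

The amplifiers of lengths $\sigma$ and $\tau$ agree for $u,w\le\sigma-\La$. Hence $\chi^\sigma=\chi^\tau$ for $u,w\le\sigma-2\La$. We have thus estimated $\pa\chi^\tau(t)$ on $\{\max(u,w)\ge\tau-3\La\}$ and on each layer $\{\sigma-3\La\le\max(u,w)\le\sigma-2\La\}$. At most $1+\ep\tau$ of these sets cover $\{t\ge0\}$. So $\|\pa\chi^\tau(t)\|\le\La^{o(1)}\theta_k$, and stage $k$ is calibrated.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

After a change which is small in $C^\alpha$, the data $U_*$ are constant near $x_2=0$. We use a Galilean transformation and the symmetry $(\vr,\vv,x_0)\mapsto(\lambda\vr,\vv/\lambda,\lambda x_0)$ to make this constant $(1,0)$. Both transformations are close to the identity if $\eta_0$ is small. By a dilation we may assume $T=1/4$. These steps change H\"older norms by a fixed factor.

Define $a_*,b_*$ on the initial line by \eqref{eq:riem}. They become functions of $u$ and $w$ through the relations $dx_0=0$ and $2dx_2=dY-dX$, that is,
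\[
(1+a_*)^2du+(1-b_*)^2dw=0,\qquad2\,dx_2=(a_*^2-1)\,du+(1-b_*^2)\,dw,
\]
with $u=w=0$ at $x_2=0$. These profiles are $O(\eta_0)$, vanish near $0$ and describe the 1D solution with data $U_*$.

Fix a large $k_0$ and let $N\ge k_0$. Applying Propositions \ref{p:amp} and \ref{p:conv} in turn, we obtain calibrated stages $N,N-1,\dots,k_0$. Denote the profiles by $a^N,b^N$ and the solution of \eqref{eq:seed} by $\chi^N$.

We check that $\chi^N$ exists up to $t=1$. It equals $\chi_{k_0}$ on $\Sigma(2T_{k_0})$. Cut it off near $\Sigma(T_{k_0})$ as in the proof of Proposition \ref{p:nonlin}. The result solves an equation with the fixed linear part $L[a_*b_*]$ and a source of size $\La_{k_0}^C\theta_{k_0}$. For large $k_0$ the usual energy estimates give existence and $|\chi^N|_{5,1}\le\La_{k_0}^C\theta_{k_0}$.

Moreover, $|\chi^N|_{s,1}$ is bounded uniformly in $N$ for every $s$. Indeed, Proposition \ref{p:nonlin} gives this on $\Sigma(2T_k)$ for some $k=k(s)$. Outside $\Sigma(T_k)$ the profiles are bounded in $C^\infty$ uniformly in $N$, and the same cutoff together with persistence of regularity applies.

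By \eqref{eq:sizes} the profiles are bounded in $C^{1/48}$, uniformly in $N$ and $k_0$. Along a subsequence, $a^N\to a$ and $b^N\to b$ uniformly, and in $C^\infty_{\rm loc}(\R\setminus\{0\})$. Also $\chi^N\to\chi$ in $C^\infty$. The limit is supported in $\CC$ and
\begin{equation}\label{eq:nonzero}
\|\pa\chi(S_k)\|=\theta_k>0\qquad\text{for all }k\ge k_0 .
\end{equation}

Multiply $\chi^N$ and $\chi$ by a cutoff in $t$ which equals $1$ for $t\le3/4$ and $0$ for $t\ge1$. For small $\eta_0$ and large $k_0$, the differential of the map $(t,z,y)\mapsto(x_0,x_1,x_2)$ in \eqref{eq:param} is uniformly close to the identity. So this map is a diffeomorphism of $\R^3$, and it fixes the origin. The hypersurface \eqref{eq:param} is thus the graph of a function $\Theta$. The flow \eqref{eq:pot} is a smooth function of $(a,b,\pa\chi)$ composed with the inverse map, and its density lies in $[\frac12,2]$.

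Let $U^N$, $\overline U^N$, $U$ and $\overline U$ be the flows given by $(a^N,b^N,\chi^N)$, $(a^N,b^N,0)$, $(a,b,\chi)$ and $(a,b,0)$. The first two are smooth irrotational solutions for $2T_{N+1}\le x_0\le1/2$, since the seed is supported in $x_0<2T_{N+1}$. They are bounded in $C^{1/48}$ and converge uniformly to $U$ and $\overline U$. Shifting them in time by $2T_{N+1}$ gives the sequences $U_n$ and $\overline U_n$. These converge in $C^{1/50}$ by interpolation.

The flows $U$ and $\overline U$ agree outside the image of $\CC$, which lies in $\{|x|\le3x_0\}$. In particular they have the same 1D initial data $U^0$, and (i) holds. As $k_0\to\infty$ we have $a\to a_*$ and $b\to b_*$ uniformly, so $U^0\to U_*$ in $C^{1/50}$ by the same interpolation.

At $x_0=2T_{N+1}$ the profiles vanish near the support of $\chi^N$. There each derivative of $\chi^N$ is bounded by a power of $\La_{N+1}$ times $\theta_{N+1}^2$. This gives (ii).

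If $U=\overline U$ on some interval $[0,x_0]$, the two potentials agree there, because they agree for large $|x_1|$. Both hypersurfaces are graphs over $(X,Y,z)$, with heights differing by $\chi$. So $\chi$ would vanish near the origin, contrary to \eqref{eq:nonzero}. This proves (iii). Property (iv) holds because $\chi$ is smooth and $a,b$ are smooth except at $u=0$ and $w=0$.

Finally, $U-\overline U$ is nonzero and has compact support. Hence the translates of $U$ in $x_1$ are distinct, and they all have the data $U^0$. The energy equality passes to uniform limits. \qed

\section{Admissibility criteria}\label{s:crit}

\begin{proof}[Proof of Theorem \ref{t:main2}]
By the symmetries used above we may assume that the constant state is $(1,0)$. Apply Theorem \ref{t:main} with $U_*=(1,0)$ and $\eta$ small. Then $U^0$, $U_n(0)$ and $\overline U_n(0)$ belong to $\mathcal D$ for large $n$.

The energy $(|\vr\vv|^2+1)/(2\vr)$ is a strictly convex function of $(\vr,\vr\vv)$. By the weak--strong uniqueness theorem of Dafermos and DiPerna \cite[Chapter 5]{Da}, a Lipschitz solution coincides with every admissible weak solution with the same data, provided both take values in a compact subset of $\{\vr>0\}$. So any map as in the theorem sends $U_n(0)$ to $U_n$ and $\overline U_n(0)$ to $\overline U_n$. Both sequences of data tend to $U^0$, while the solutions tend to $U\neq\overline U$.
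\end{proof}

The argument does not depend on the form of the criterion, which may be local or global. A criterion which accepts smooth solutions and is stable under uniform limits accepts a continuum of solutions with the data $U^0$. Irrotationality, continuity and the energy equality are of this kind, separately or together. The criteria of maximal dissipation considered in \cite{BKM} cannot distinguish $U$ from $\overline U$, since both have zero dissipation measure. If they select some other solution, then by Theorem \ref{t:main2} the selection is discontinuous.

The theorems carry over to every space dimension larger than two by adding variables on which nothing depends. The graphs $Z(X,Y,z)$ of Section \ref{s:proof} also show that limits in $C^{1,\alpha}$ of smooth timelike minimal hypersurfaces of $\R^{1+3}$ are not determined by their Cauchy data.

Our data oscillate at infinitely many scales. We do not know whether limits of smooth solutions can be non--unique for the Riemann data of \cite{BKM}. The construction also uses the linear degeneracy of \eqref{eq:chap}, since for a polytropic gas the wave trains would form shocks.

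\begin{thebibliography}{99}

\bibitem{AW} L. Abbrescia, W. W. Y. Wong, Global nearly-plane-symmetric solutions to the membrane equation, arXiv:1903.03553.

\bibitem{BC} B. M. Barbashov, N. A. Chernikov, Solution of the two plane wave scattering problem in a nonlinear scalar field theory of the Born--Infeld type, Sov. Phys. JETP 24 (1967).

\bibitem{BH} M. Bordemann, J. Hoppe, The dynamics of relativistic membranes. Reduction to 2-dimensional fluid dynamics, Phys. Lett. B 317 (1993).

\bibitem{BM} D. W. Boutros, S. Markfelder, Non-uniqueness of global-in-time admissible weak solutions to the isentropic compressible Euler equations for a dense set of initial data, arXiv:2606.14308.

\bibitem{BBM} J. Braden, J. R. Bond, L. Mersini-Houghton, Cosmic bubble and domain wall instabilities I: parametric amplification of linear fluctuations, arXiv:1412.5591.

\bibitem{BJL} A. Bressan, Y. Jiang, H. Liu, Numerical study of non-uniqueness for 2D compressible isentropic Euler equations, arXiv:2009.09494.

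\bibitem{BrMu} A. Bressan, R. Murray, On self-similar solutions to the incompressible Euler equations, J. Differential Equations 269 (2020).

\bibitem{BKM} J. B\v rezina, O. Kreml, V. M\'acha, Non--uniqueness of delta shocks and contact discontinuities in the multi--dimensional model of Chaplygin gas, arXiv preprint (2018).

\bibitem{CDK} E. Chiodaroli, C. De Lellis, O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, Comm. Pure Appl. Math. 68 (2015).

\bibitem{CK} E. Chiodaroli, O. Kreml, On the energy dissipation rate of solutions to the compressible isentropic Euler system, Arch. Ration. Mech. Anal. 214 (2014).

\bibitem{Ch} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.

\bibitem{Co} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

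\bibitem{CP} M. P. Coiculescu, S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, arXiv preprint (2025).

\bibitem{CM} R. Coifman, Y. Meyer, Commutateurs d'int\'egrales singuli\`eres et op\'erateurs multilin\'eaires, Ann. Inst. Fourier 28 (1978).

\bibitem{CJS} F. Colombini, E. Jannelli, S. Spagnolo, Non-uniqueness in hyperbolic Cauchy problems, Ann. of Math. 126 (1987).

\bibitem{Da} C. M. Dafermos, {\em Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{DLS} C. De Lellis, L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{GK} V. Giri, H. Kwon, On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations, Arch. Ration. Mech. Anal. 245 (2022).

\bibitem{Ho} K. Horimoto, Non-uniqueness of admissible weak solutions to the two-dimensional barotropic compressible Euler system with contact discontinuities, arXiv:2603.23921.

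\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.

\bibitem{KS} S. G. Krupa, L. Sz\'ekelyhidi Jr., Contact discontinuities for 2-D isentropic Euler are unique in 1-D but wildly non-unique otherwise, arXiv:2409.11296.

\bibitem{Ma} S. Markfelder, A new convex integration approach for the compressible Euler equations and failure of the local maximal dissipation criterion, Nonlinearity 37 (2024).

\bibitem{MP} S. Markfelder, V. Pellhammer, The local least action criterion fails as a selection criterion for weak solutions of the compressible Euler equations, arXiv:2606.16685.

\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I, arXiv:1805.09426.

\end{thebibliography}

\end{document}
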